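\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Cyl}{\mathrm{Cyl}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\Pb}{\mathscr{P}}
\newcommand{\Py}{\mathcal{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Nm}{\mathcal{N}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}

\title[Ricci curvature and spectra of pyramids]{Stability of lower bounds of Ricci curvature and convergence of spectra in Gromov's space of pyramids}
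\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C23; Secondary 49Q22, 58J50}
\keywords{pyramid, curvature-dimension condition, Cheeger energy functional, metric measure foliation, spectral convergence}

\begin{document}

\begin{abstract}
Every sequence of metric measure spaces has a subsequence converging weakly to a pyramid in the sense of Gromov. We prove that each pyramid is represented by an extended metric measure space over which all sequences converging to that pyramid have, asymptotically, a metric measure foliation. We deduce that $\CD(K,\infty)$ and $\RCD(K,\infty)$ are stable under weak convergence and that the Cheeger energy functionals Mosco converge. This gives a compactness theorem without any bound on the dimension, and answers a question of Gigli, Suzuki, and Vincini for these two conditions. We also prove that the min-max eigenvalues converge along every weakly convergent sequence of $\RCD(0,\infty)$ spaces. In particular, the Neumann eigenvalues of convex bodies are stable under perturbations of small relative volume, uniformly in the dimension.
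\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The curvature-dimension condition $\CD(K,N)$ of Lott-Villani \cite{LV} and Sturm \cite{St}, and its Riemannian version \cite{AGS2}, owe much of their use to two facts. They are stable under convergence of spaces, and for finite $N$ Gromov's precompactness theorem supplies convergent subsequences. The first fact persists for $N=\infty$. Gigli-Mondino-Savar\'e \cite{GMS} proved it for the pmG-convergence, together with the convergence of the Cheeger energies and the heat flows. Funano-Shioya \cite{FS}, Ozawa-Yokota \cite{OY}, and Gigli-Vincini \cite{GV} extended these results to the weaker convergence in the observable distance $d_{\mathrm{conc}}$. The second fact fails for both notions. For instance, the spheres $S^n(\sqrt n)$ have no $d_{\mathrm{conc}}$-convergent subsequence \cite{Sh}, although their Ricci curvatures converge, and so does their $k$-th eigenvalue for each $k$.

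Kazukawa \cite{K} asked how much of the theory survives for sequences that do not pmG-converge. He treated the case where each space has a metric measure foliation in the sense of Galaz-Garc\'ia, Kell, Mondino, and Sosa \cite{GKMS} and the quotient spaces converge. This covers the spheres, which are foliated by the distance from a point. A general space, however, comes with no such foliation, and a quotient sees only a part of the spectrum.

There is a convergence for which compactness always holds. From now on all reference measures are probability measures. Gromov \cite{Gr} associates with a space the family of its $1$-Lipschitz images, called its pyramid, and the set $\Pi$ of all pyramids is compact under weak convergence \cite{Sh}. Gigli-Suzuki-Vincini \cite{GSV} recently showed that every pyramid is represented by an extended metric measure space, in which distances may be infinite. They obtained the $\Gamma$-$\limsup$ inequality for the Cheeger energies and the stability of the Poincar\'e and log-Sobolev inequalities. They ask in \cite[Section 1.2]{GSV} whether curvature bounds can be formulated intrinsically for pyramids, and how they behave under weak convergence. For sequences that increase in the Lipschitz order, stability is a theorem of Suzuki-Yokota \cite{SY}.

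Our first theorem settles the general case for $\CD(K,\infty)$ and $\RCD(K,\infty)$. The reason behind it is that the foliation assumed in \cite{K} always exists in an asymptotic sense (Definition \ref{amf}). We abbreviate metric measure space to m.m.~space.

\begin{thm}\label{main}
Every pyramid $\Py$ is represented by an extended m.m.~space $Y$ with the following property. For any sequence $\{X_n\}$ of extended m.m.~spaces converging weakly to $\Py$, there are $1$-Lipschitz maps $p_n:X_n\to Y$ forming an asymptotic metric measure foliation, and (1)--(4) hold for any $K\in\R$.
\begin{enumerate}
\item If all $X_n$ satisfy $\CD(K,\infty)$, then so does $Y$.
\item In that case, $\Ch^{X_n}$ Mosco converges to $\Ch^Y$.
\item If all $X_n$ satisfy $\RCD(K,\infty)$, then so does $Y$. The heat semigroups converge strongly, and every point of the spectrum $\sigma(\Delta_Y)$ is a limit of points of $\sigma(\Delta_{X_n})$.
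\item If all $X_n$ are (non-extended) $\RCD(K,\infty)$ spaces, then $Y$ also satisfies the gradient estimate \eqref{BE} and the evolution variational inequality \eqref{EVI}.
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}
\item The space $Y$ is chosen before the sequence, and no subsequence is taken. Any \emph{maximal} representative of $\Py$ (Definition \ref{maximal}) will do. An arbitrary representative will not (Example \ref{badrep}).
\item If $\Py$ is the pyramid of an m.m.~space, then its representative is unique \cite{GSV}, and we recover the stability and Mosco convergence theorems of \cite{FS,OY,GV}. Our proofs do not use those theorems. Unlike \cite{GMS,K}, we do not treat infinite measures.
\end{enumerate}
\end{rem}

A pyramid $\Py$ determines a compact set $\M(\Py)$ of measures on an infinite-dimensional cube $Q$, namely those whose finite-dimensional marginals belong to $\Py$. Condition (4) below thus refers to $\Py$ alone.

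\begin{cor}\label{cpt}
For a pyramid $\Py$ and $K\in\R$, the following are equivalent.
\begin{enumerate}
\item $\Py$ is a weak limit of extended $\CD(K,\infty)$ spaces.
\item Some representative of $\Py$ satisfies $\CD(K,\infty)$.
\item Every maximal representative of $\Py$ satisfies $\CD(K,\infty)$.
\item $(Q,m)$ satisfies $\CD(K,\infty)$ for a residual set of $m\in\M(\Py)$.
\end{enumerate}
Such pyramids form a compact subset of $\Pi$. The same statements hold for $\RCD(K,\infty)$.
\end{cor}

Our second theorem concerns the min-max eigenvalues
\[
\lambda_k(X):=\inf_{\substack{V\subset W^{1,2}(X)\\ \dim V=k+1}}\ \sup_{f\in V\setminus\{0\}}\frac{2\Ch^X(f)}{\|f\|_2^2}\in[0,\infty].
\]
All $\RCD(K,\infty)$ representatives of a pyramid $\Py$ have the same $\lambda_k$ (Lemma \ref{usc}), which we denote by $\lambda_k(\Py)$.

\begin{thm}\label{main2}
If m.m.~spaces $X_n$ satisfying $\RCD(0,\infty)$ converge weakly to a pyramid $\Py$, then
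\[
\lim_{n\to\infty}\lambda_k(X_n)=\lambda_k(\Py)\qquad\text{for every }k\in\N.
\]
\end{thm}

The spectral convergence theorem of \cite{GMS} requires a uniform compactness assumption, such as $K>0$ or a diameter bound; see \cite{GV} for the case of concentration and \cite[Question 6.5]{F} for an earlier question. Theorem \ref{main2} has no such assumption, and the spectra need not be discrete. To our knowledge it is new even for the pmG-convergence. It is false for every $K<0$ (Example \ref{negK}). Compactness turns it into a uniform statement.

\begin{cor}\label{unif}
For any $k\in\N$ and $\varepsilon>0$ there is $\delta=\delta(k,\varepsilon)>0$ such that (1) and (2) hold.
\begin{enumerate}
\item If $X,X'$ are $\RCD(0,\infty)$ m.m.~spaces, $\lambda_k(X)=1$, and $d_{\mathrm{conc}}(X,X')<\delta$, then $|\lambda_k(X')-1|<\varepsilon$.
\item If $\mu,\mu'$ are probability measures with log-concave densities on a Euclidean space of any dimension and $\|\mu-\mu'\|_{\mathrm{TV}}<\delta$, then $|\lambda_k(\mu')/\lambda_k(\mu)-1|<\varepsilon$.
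\end{enumerate}
\end{cor}

Part (2) includes the Neumann eigenvalues of convex bodies. For $k=1$, E.~Milman \cite[Theorem 5.5]{M} obtained a dimension-free comparison up to a constant factor; here the factor tends to $1$. Our $\delta$ is not explicit.

The proofs have three ingredients. First, a truncated transport cost is detected, up to a small error, by a number of Lipschitz functions that does not depend on the space. With the Baire category theorem, this produces the foliations (Section 3). The construction is modelled on existentially closed structures in model theory, and also resembles that of local-global limits of graphs \cite{HLS}. Second, we obtain the $\liminf$ inequality for the Cheeger energies by linearizing the HWI inequality of Otto-Villani \cite{OV} (Section 4.2). The use of the convexity of the entropy for this purpose goes back to \cite{G,GMS}. Third, we prove that in nonnegative curvature a test function on a very small set can be traded for a bounded test function on a set of any prescribed larger size, with almost the same Rayleigh quotient (Lemma \ref{tail}). Eigenfunctions that disappear in the limit therefore leave essential spectrum behind.

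\section{Preliminaries}

We refer to \cite{V} for optimal transport, to \cite{Sh,GSV} for pyramids, and to \cite{AGS1} for calculus on extended spaces.

\subsection{Extended metric measure spaces and optimal transport theory}

An \emph{extended m.m.~space} $(X,d,m)$ consists of a Polish space $X$, a Borel probability measure $m$, and a complete, lower semicontinuous distance $d:X\times X\to[0,\infty]$ such that $d$-convergence implies convergence in $X$. It is an \emph{m.m.~space} if $d$ is finite and induces the topology; in that case we replace $X$ by the support of $m$. Lipschitz maps are always assumed to be Borel.

We equip the compact product space $Q:=\prod_{i\in\N}[-i,i]$ with the distance $d(y,y'):=\sup_i|y_i-y_i'|$. Any measure $m$ in the set $\Pb(Q)$ of Borel probability measures gives an extended m.m.~space $(Q,m)$, which we call \emph{standard}. We write $m_{[l]}$ for the law of the first $l$ coordinates, and we give the coordinate spaces $\R^l$ the $\ell_\infty$-norm. A countable family of bounded $1$-Lipschitz functions defines a $1$-Lipschitz map to $Q$: place them in distinct coordinates of sufficiently large index, and put $0$ in the other coordinates. We say that this map \emph{lists} the family.

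\begin{lem}\label{embed}
Every extended m.m.~space $X$ has a $1$-Lipschitz map $\iota:X\to Q$ that is isometric on a Borel set of full measure.
\end{lem}

\begin{proof}
Take compact sets $C_j$ whose union has full measure. List the functions $d(\cdot,C_j\cap\overline U)\wedge R$, where $j,R\in\N$ and $U$ runs over a countable base. They are lower semicontinuous and $1$-Lipschitz. If $x\in C_j$ and $r<d(x,x')$, then $d(\cdot,x')>r$ on $\overline U$ for some $U\ni x$. Hence $d(\iota(x),\iota(x'))\ge r$.
\end{proof}

We call $(Q,\iota_*m)$ a \emph{standard copy} of $X$. For $\mu,\nu\in\Pb(X)$ and $R\in\N$, put
\[
W_2(\mu,\nu)^2:=\min_\pi\int d^2\,d\pi,\qquad T_R(\mu,\nu):=\min_\pi\int(d\wedge R)^2\,d\pi,
\]
where $\pi$ runs over the transport plans between $\mu$ and $\nu$. We use three elementary properties.
\begin{itemize}
\item[(T1)] Push-forward by a $1$-Lipschitz map does not increase $W_2$ or $T_R$. Every plan between the push-forwards lifts to a plan between $\mu$ and $\nu$. In particular, a map that is isometric on a set carrying $\mu$ and $\nu$ preserves both quantities.
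\item[(T2)] On $Q$ we have $T_R(\mu,\nu)=\sup_lT_R(\mu_{[l]},\nu_{[l]})$, and likewise for $W_2$. Thus both are weakly lower semicontinuous.
\item[(T3)] $T_R$ is $R^2$-Lipschitz in each variable for the total variation norm.
\end{itemize}
Here (T1) and (T3) follow by gluing plans, and (T2) follows from the compactness of the set of plans and monotone convergence.

\subsection{Pyramids}

Write $Z\prec X$ if there is a measure-preserving map $X\to Z$ that is $1$-Lipschitz on a set of full measure. A \emph{pyramid} is a nonempty set of isomorphism classes of m.m.~spaces that is closed for the box distance, and is downward closed and directed for $\prec$. \emph{Weak convergence} of pyramids is Kuratowski convergence for the box distance. The pyramid $\Py_X$ of an extended m.m.~space $X$ is the closure of the set of m.m.~spaces $Z\prec X$. We say that $X$ \emph{represents} $\Py_X$, and that $X_n$ converges weakly to $\Py$ if $\Py_{X_n}$ does.

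Let $\M(\Py;N,R)$ be the compact set of $\nu\in\Pb([-R,R]^N)$ such that $(\R^N,\nu)\in\Py$. The following facts are in \cite[Chapters 5 and 6]{Sh} and \cite[Section 3]{OS}.
\begin{itemize}
\item[(P1)] Weak convergence is induced by a compact metric on $\Pi$, for which $X\mapsto\Py_X$ is $1$-Lipschitz with respect to $d_{\mathrm{conc}}$.
\item[(P2)] $\Py\subset\Py'$ if and only if $\M(\Py;N,R)\subset\M(\Py';N,R)$ for all $N,R\in\N$.
\item[(P3)] $\Py_n\to\Py$ weakly if and only if $\M(\Py_n;N,R)\to\M(\Py;N,R)$ in the Hausdorff sense for all $N,R\in\N$.
\end{itemize}
The set $\M(\Py_X;N,R)$ is the closure of the set of laws of $1$-Lipschitz maps $X\to[-R,R]^N$. Maps defined only almost everywhere give nothing more: by Lusin's theorem, we may restrict each component $f$ to a large compact set $C$ on which it is continuous, extend it by $\min_{z\in C}(f(z)+d(\cdot,z))$, and truncate. We set
\[
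\M(\Py):=\{m\in\Pb(Q)\mid(\R^l,m_{[l]})\in\Py\text{ for all }l\}.
\]
This is a nonempty compact metrizable space.

\begin{lem}\label{meas}
\begin{enumerate}
\item $m\in\M(\Py)$ if and only if $\Py_{(Q,m)}\subset\Py$.
\item Let $(X_n,d_n,m_n)$ converge weakly to $\Py$. If $p_n:X_n\to Q$ are $1$-Lipschitz, then all limit points of ${p_n}_*m_n$ lie in $\M(\Py)$. Conversely, every $m\in\M(\Py)$ is the limit of such a sequence.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), by (P2) it is enough to approximate a bounded $1$-Lipschitz function $f$ on $Q$, in measure, by $1$-Lipschitz functions of finitely many coordinates. Let $f$ be continuous on a compact set $C$ of large measure, and put $d_l(y,y'):=\max_{i\le l}|y_i-y_i'|$. The open sets $\{f(y)-f(y')<d_l(y,y')+\varepsilon\}$ increase to $C\times C$, so one of them equals $C\times C$. For that $l$, the function $\min_{z\in C}(f(z)+d_l(\cdot,z))$ is within $\varepsilon$ of $f$ on $C$.

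The first claim of (2) follows from (P3). For the second, (P3) gives $1$-Lipschitz maps $X_n\to\R^l$ whose laws converge to $m_{[l]}$. Truncate the $i$-th component to $[-i,i]$, append zeros, and let $l$ tend to infinity sufficiently slowly with $n$.
\end{proof}

\subsection{Sobolev space and curvature-dimension conditions}

For a Lipschitz function $f$, let
\[
\lip f(x):=\lim_{r\downarrow0}\ \sup_{0<d(x,x')<r}\frac{|f(x)-f(x')|}{d(x,x')},
\]
with $\sup\emptyset=0$. This function is universally measurable. The \emph{Cheeger energy} $\Ch^X(f)$ of $f\in L^2(m)$ is the infimum of $\liminf_j\frac12\|\lip f_j\|_2^2$ over all bounded Lipschitz $f_j\to f$ in $L^2(m)$. On its domain $W^{1,2}(X)$ it equals $\frac12\int|Df|^2dm$, where $|Df|$ is the minimal relaxed gradient \cite[Section 4]{AGS1}. Pullback by a measure-preserving $1$-Lipschitz map does not increase it.

The entropy is $\Ent_m(\rho m):=\int\rho\log\rho\,dm$, and is $+\infty$ for measures that are not absolutely continuous. It is jointly weakly lower semicontinuous in the two measures, and it does not increase when both are pushed forward by a map.

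\begin{dfn}
An extended m.m.~space satisfies $\CD(K,\infty)$ if any $\mu_0,\mu_1$ of finite entropy with $W_2(\mu_0,\mu_1)<\infty$ are joined by a $W_2$-geodesic $(\mu_t)_{t\in[0,1]}$ such that
\begin{equation}\label{CD}
\Ent_m(\mu_t)\le(1-t)\Ent_m(\mu_0)+t\Ent_m(\mu_1)-\frac K2t(1-t)W_2(\mu_0,\mu_1)^2.
\end{equation}
It satisfies $\RCD(K,\infty)$ if in addition $\Ch^X$ is a quadratic form.
\end{dfn}

For m.m.~spaces these are the usual conditions, by \cite[Lemma 2.9]{K}. We need the HWI inequality in the following form. Its well-known proof is recalled in the appendix.

\begin{lem}\label{HWI}
Let $X$ be an extended $\CD(K,\infty)$ space and $\rho$ a bounded Lipschitz probability density with $\inf\rho>0$. If $\nu$ has finite entropy and $W:=W_2(\rho m,\nu)<\infty$, then
\[
\Ent_m(\rho m)-\Ent_m(\nu)\le W\Big(\int\frac{(\lip\rho)^2}{\rho}\,dm\Big)^{1/2}-\frac K2W^2.
\]
\end{lem}

When $\Ch^X$ is quadratic, we write $\E:=2\Ch^X$ and use the same letter for the bilinear form. We denote by $\Delta_X\ge0$ the associated self-adjoint operator, and put $H_t:=e^{-t\Delta_X}$ and $H_t(\rho m):=(H_t\rho)m$. On a non-extended $\RCD(K,\infty)$ space the following hold \cite{AGS2,AGMR,Sa}.
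\begin{itemize}
\item[(R1)] $\E$ is a strongly local Dirichlet form with carr\'e du champ $|Df|^2$.
\item[(R2)] If $f\in W^{1,2}(X)$ and $|Df|\le L$, then $f$ has an $L$-Lipschitz version. If $f$ is bounded and $t>0$, then $H_tf$ has a $C(K,t)\|f\|_\infty$-Lipschitz version.
\item[(R3)] For $f\in W^{1,2}(X)$,
\begin{equation}\label{BE}
|DH_tf|\le e^{-Kt}H_t|Df|\quad m\text{-a.e.}
\end{equation}
\item[(R4)] For $\mu,\nu$ of finite entropy and finite second moment,
\begin{equation}\label{EVI}
\begin{split}
&e^{Kt}W_2(H_t\mu,\nu)^2-W_2(\mu,\nu)^2\\
&\qquad\le2\big(\Ent_m(\nu)-\Ent_m(H_t\mu)\big)\int_0^te^{Ks}\,ds.
\end{split}
\end{equation}
\end{itemize}
In Theorem \ref{main} (4), we assert \eqref{EVI} for all $\mu,\nu$ of finite entropy with $W_2(\mu,\nu)<\infty$.

\section{Asymptotic metric measure foliation}

\subsection{Definition and lifting of transport plans}

Let $(X_n,d_n,m_n)$ be extended m.m.~spaces, $Y=(Q,m)$ a standard space, and $p_n:X_n\to Y$ $1$-Lipschitz maps such that ${p_n}_*m_n\to m$ weakly.

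For $q\in\{1,2\}$, we say that $f_n\in L^q(m_n)$ converges \emph{$L^q$-strongly} to $f\in L^q(m)$ if $\|f_n-\varphi\circ p_n\|_q\to\|f-\varphi\|_q$ for all $\varphi\in C(Q)$. We say that $f_n$ converges \emph{weakly} to $f\in L^2(m)$ if $\sup_n\|f_n\|_2<\infty$ and $\int f_n\,\varphi\circ p_n\,dm_n\to\int f\varphi\,dm$ for all $\varphi\in C(Q)$. Strong convergence without an exponent refers to $L^2$. These are the notions of \cite{KS,K}, and the density of $C(Q)$ gives their usual properties:
\begin{itemize}
\item Every function is a strong limit, and a bounded function is the strong limit of a uniformly bounded sequence.
\item Strong convergence is preserved by linear combinations and by composition with Lipschitz functions. It implies convergence of the laws. For uniformly bounded sequences it does not depend on $q$.
\item An $L^2$-bounded sequence has a weakly convergent subsequence, and the $L^1$- and $L^2$-norms are weakly lower semicontinuous. The inner product of a weakly and a strongly convergent sequence converges.
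\end{itemize}

\begin{dfn}[Asymptotic metric measure foliation]\label{amf}
We call $\{p_n\}$ an \emph{asymptotic metric measure foliation} over $Y$ if
\begin{equation}\label{fol}
\lim_{n\to\infty}T_R(\rho_nm_n,\sigma_nm_n)=T_R(\rho m,\sigma m)
\end{equation}
for all $R\in\N$ and all probability densities $\rho_n,\sigma_n$ converging $L^1$-strongly to $\rho,\sigma$. A single map $p:X\to Y$ is a \emph{foliation map} if the constant sequence has this property.
\end{dfn}

The model for this definition is \cite[Lemma 3.21]{K}, which says that the pullback of measures along a metric measure foliation is isometric. We truncate the cost so that sets of small measure can be ignored.

Let $\Cyl$ be the space of smooth functions of finitely many coordinates on $Q$. Fix a countable set $\D\subset\Cyl$ of strictly positive functions that is uniformly dense among the positive continuous functions. For $a\in\D$, let $m^a$ and $m_n^a$ be the probability measures proportional to $am$ and $(a\circ p_n)m_n$. The lower bound in \eqref{fol} always holds, by (T1) and (T2). By (T3), condition \eqref{fol} is therefore equivalent to
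\begin{equation}\label{folD}
\limsup_{n\to\infty}T_R(m_n^a,m_n^b)\le T_R(m^a,m^b)\qquad(a,b\in\D,\ R\in\N).
\end{equation}

\begin{lem}\label{lift}
Let $\{p_n\}$ be an asymptotic metric measure foliation. Let $\rho_n,\sigma_n$ be uniformly bounded probability densities converging strongly to $\rho,\sigma$, and suppose $W:=W_2(\rho m,\sigma m)<\infty$. Then there are compactly supported measures $\pi_n$ on $X_n\times X_n$, with marginals at most $\rho_nm_n$ and $\sigma_nm_n$, such that
\[
\pi_n(X_n\times X_n)\to1,\qquad\limsup_{n\to\infty}\int d_n^2\,d\pi_n\le W^2.
\]
The normalized marginals $\mu_n,\nu_n$ of $\pi_n$ have uniformly bounded densities converging strongly to $\rho,\sigma$. Their entropies converge to those of $\rho m,\sigma m$, and $W_2(\mu_n,\nu_n)\to W$.
\end{lem}

\begin{proof}
By \eqref{fol} we can let $R_n\to\infty$ so slowly that $T_{R_n}(\rho_nm_n,\sigma_nm_n)\le W^2+1/R_n$ for large $n$. An optimal plan gives the set $\{d_n\ge R_n\}$ mass at most $(W^2+1)/R_n^2$. Let $\pi_n$ be its restriction to a compact subset of $\{d_n<R_n\}$ that misses at most $1/n$ of the remaining mass. The bound $\liminf_nW_2(\mu_n,\nu_n)\ge W$ follows from (T1) and (T2), and the other assertions are immediate.
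\end{proof}

\subsection{Existence of foliations and maximal representatives}

The point of the next lemma is that $N$ does not depend on the space.

\begin{lem}\label{reduce}
Let $R\in\N$, $\varepsilon>0$, and $N:=\lfloor R^2/\varepsilon\rfloor+1$. For any extended m.m.~space $(X,d,m)$ and any probability measures $\mu,\nu\ll m$, there is a $1$-Lipschitz map $F:X\to[0,R]^N$ with
\[
T_R(F_*\mu,F_*\nu)\ge T_R(\mu,\nu)-2\varepsilon.
\]
\end{lem}

\begin{proof}
By Lemma \ref{embed}, (T1), and (T2), we may assume, at the cost of one $\varepsilon$, that $X$ is a compact subset of some $\R^l$. Kantorovich duality gives continuous functions $\varphi,\psi$ with $0\le\varphi\le R^2$ and
\[
\varphi(x)+\psi(x')\le(d(x,x')\wedge R)^2,\qquad\int\varphi\,d\mu+\int\psi\,d\nu=T_R(\mu,\nu).
\]
Put $F_j:=d(\cdot,\{\varphi\ge j\varepsilon\})\wedge R$ for $0\le j<N$. Given $x,x'$, take $j:=\lfloor\varphi(x)/\varepsilon\rfloor$. Then $F_j(x)=0$, and so
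\[
\|F(x)-F(x')\|_\infty^2\ge F_j(x')^2\ge j\varepsilon+\psi(x')\ge\varphi(x)+\psi(x')-\varepsilon.
\]
Integrate this against a lift of an optimal plan between $F_*\mu$ and $F_*\nu$.
\end{proof}

An \emph{observable} of $\{X_n\}$ is a uniformly bounded sequence of $1$-Lipschitz functions $u_n:X_n\to\R$.

\begin{prop}\label{adapted}
Given extended m.m.~spaces $X_n$ and countably many observables, there is a subsequence with an asymptotic metric measure foliation $\{p_n\}$ that has each of these observables as a coordinate.
\end{prop}

\begin{proof}
Partition $\N$ into infinite sets $I_0,I_1,\dots$, and list the given observables in the coordinates $I_0$. Suppose that the coordinates of $p_n$ in $I_0\cup\dots\cup I_j$ are defined. Then so is $m_n^a$ for each $a\in\D$ depending only on these coordinates. For all such $a,b$ and all $R,1/\varepsilon\in\N$, apply Lemma \ref{reduce} to $m_n^a,m_n^b$ to get maps $F_n:X_n\to[0,R]^N$. As $N$ is independent of $n$, their components form countably many observables. List them in the coordinates $I_{j+1}$.

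This defines $p_n:X_n\to Q$. Pass to a subsequence along which ${p_n}_*m_n$ converges to some $m$. Each quadruple $(a,b,R,\varepsilon)$ is treated at some stage, and then $F_n=F\circ p_n$ for a fixed projection $F$ onto $N$ coordinates. Since $T_R$ is weakly continuous on $\Pb([0,R]^N)$,
\[
\limsup_nT_R(m_n^a,m_n^b)\le T_R(F_*m^a,F_*m^b)+2\varepsilon\le T_R(m^a,m^b)+2\varepsilon.
\]
This proves \eqref{folD}.
\end{proof}

The base in Proposition \ref{adapted} depends on the sequence. We next find one that serves all sequences with a given weak limit.

\begin{dfn}[Maximal representative]\label{maximal}
A standard space $Y$ is a \emph{maximal representative} of $\Py$ if $\Py_Y=\Py$ and every measure-preserving $1$-Lipschitz map $p:X\to Y$ from an extended m.m.~space with $\Py_X\subset\Py$ is a foliation map.
\end{dfn}

\begin{thm}\label{generic}
For every pyramid $\Py$, the space $(Q,m)$ is a maximal representative of $\Py$ for a residual set of $m\in\M(\Py)$.
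\end{thm}

\begin{proof}
Fix $\nu\in\M(\Py;N,R)$ and $\varepsilon>0$. Consider the set of $m\in\M(\Py)$ under which some $N$ coordinates have a joint law at Prohorov distance less than $\varepsilon$ from $\nu$. It is open. To see that it is dense, take $m\in\M(\Py)$ and $l\in\N$. Since $\Py$ is directed, some $X\in\Py$ dominates both $(\R^l,m_{[l]})$ and $(\R^N,\nu)$. Use the first of these two maps for the first $l$ coordinates, and list the components of the second in later coordinates. The law of the resulting map $X\to Q$ lies in our set and has the marginal $m_{[l]}$. Now let $N,R,1/\varepsilon$ run over $\N$ and $\nu$ over countable dense sets. By (P2) and Lemma \ref{meas} (1), $\Py_{(Q,m)}=\Py$ for a residual set of $m$.

For $a,b\in\D$ and $R\in\N$, the function $\tau_{a,b,R}(m):=T_R(m^a,m^b)$ is bounded and lower semicontinuous on $\M(\Py)$. Its points of continuity therefore form a residual set. Let $m$ be a point of continuity of all these functions. Let $p:(X,m_X)\to(Q,m)$ be measure-preserving and $1$-Lipschitz, with $\Py_X\subset\Py$.

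Define $p^l:X\to Q$ by keeping the first $l$ coordinates of $p$ and listing, in the later ones, the components of the map $\iota$ of Lemma \ref{embed}. The measures $\nu_l:=p^l_*m_X$ belong to $\M(\Py)$ and converge to $m$. Let $m_X^a$ be the probability measure proportional to $(a\circ p)m_X$. The map $p^l$ is isometric on a set of full measure. Hence, once $a$ and $b$ depend only on the first $l$ coordinates, (T1) gives
\[
T_R(m_X^a,m_X^b)=\tau_{a,b,R}(\nu_l).
\]
The right-hand side tends to $T_R(m^a,m^b)$. By \eqref{folD}, $p$ is a foliation map.
\end{proof}

\begin{thm}\label{universal}
Let $Y=(Q,m)$ be a maximal representative of $\Py$. Then every sequence of extended m.m.~spaces converging weakly to $\Py$ has an asymptotic metric measure foliation over $Y$.
\end{thm}

\begin{proof}
Lemma \ref{meas} gives $1$-Lipschitz maps $p_n:X_n\to Q$ with ${p_n}_*m_n\to m$. Fix $a,b,R,\varepsilon$, and take $F_n$ from Lemma \ref{reduce} for $m_n^a,m_n^b$. Choose a subsequence that realizes the $\limsup$ in \eqref{folD} and along which $(p_n,F_n)_*m_n$ converges to a measure $m_X$ on $X:=Q\times[0,R]^N$.

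Give $X$ the supremum distance, and denote its two projections by $p$ and $F$. After relabelling the coordinates, Lemma \ref{meas} shows that $\Py_X\subset\Py$. So $p$ is a foliation map, and
\begin{align*}
\limsup_nT_R(m_n^a,m_n^b)-2\varepsilon&\le T_R(F_*m_X^a,F_*m_X^b)\\
&\le T_R(m_X^a,m_X^b)=T_R(m^a,m^b).
\end{align*}
Letting $\varepsilon\to0$ proves \eqref{folD}.
\end{proof}

\section{Convergence under the asymptotic foliation}

In Sections 4.1--4.3, $\{p_n:X_n\to Y\}$ is an arbitrary asymptotic metric measure foliation over a standard space $Y=(Q,m)$.

\subsection{Stability of the curvature-dimension condition}

\begin{thm}\label{stabCD}
If all $X_n$ satisfy $\CD(K,\infty)$, then so does $Y$.
\end{thm}

\begin{proof}
Let $\mu_i=\rho_im$, $i=0,1$, have finite entropy, with $W:=W_2(\mu_0,\mu_1)<\infty$.

Suppose first that the densities are bounded. Take approximations $\mu_0^n,\mu_1^n$ from Lemma \ref{lift}, and join them by a geodesic $(\mu_t^n)$ satisfying \eqref{CD}. The measures $\nu_t^n:={p_n}_*\mu_t^n$ satisfy
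\[
W_2(\nu_s^n,\nu_t^n)\le|s-t|W_2(\mu_0^n,\mu_1^n),\qquad\Ent_{{p_n}_*m_n}(\nu_t^n)\le\Ent_{m_n}(\mu_t^n).
\]
Let $(\mu_t)$ be a cluster point of these curves in the compact space $\Pb(Q)^{[0,1]}$. It has the prescribed endpoints, and $W_2(\mu_s,\mu_t)\le|s-t|W$ by (T2). So it is a geodesic. The right-hand sides of \eqref{CD} converge by Lemma \ref{lift}, and the lower semicontinuity of the entropy gives \eqref{CD} for $(\mu_t)$.

In general, restrict an optimal plan to $\{(y,y')\mid\rho_0(y)\le j,\ \rho_1(y')\le j\}$. Its marginals have bounded densities increasing to $\rho_0,\rho_1$ as $j\to\infty$. After normalization their entropies converge, by dominated convergence. Their $W_2$-distance tends to $W$, by construction and (T2). Join them by the geodesics just obtained, and take a cluster point again.
\end{proof}

\begin{ex}\label{badrep}
Let $\gamma$ be the standard Gaussian measure on $\R$, let $\Gamma^\infty:=(\R^\N,\ell_2,\gamma^{\otimes\N})$, and let $Z:=(\R,|\cdot|\wedge1,\gamma)$. For $\ell_2$-products we have
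\[
\Gamma^\infty\prec\Gamma^\infty\times Z\prec\Gamma^\infty\times(\R,|\cdot|,\gamma)\cong\Gamma^\infty.
\]
So $\Gamma^\infty\times Z$ represents $\Py_{\Gamma^\infty}$, which is the weak limit of $S^n(\sqrt n)$ \cite{Sh,GSV}. The projection to a standard copy of $Z$ is a foliation map. Since $Z$ is not a length space, it satisfies no $\CD(K,\infty)$ condition. By Theorem \ref{stabCD}, neither does $\Gamma^\infty\times Z$.
\end{ex}

\subsection{Variational convergence of Cheeger energy functionals}

\begin{thm}\label{mosco}
If all $X_n$ satisfy $\CD(K,\infty)$, then $\Ch^{X_n}$ Mosco converges to $\Ch^Y$. That is:
\begin{enumerate}
\item if $f_n\to f$ weakly, then $\Ch^Y(f)\le\liminf_n\Ch^{X_n}(f_n)$;
\item every $f\in L^2(m)$ is the strong limit of a sequence $f_n$ with $\Ch^{X_n}(f_n)\to\Ch^Y(f)$.
\end{enumerate}
\end{thm}

We first work with another functional on $Y$. For $F\in\Cyl$ put $|\nabla F|:=\sum_i|\partial_iF|$. This function is continuous, and $\lip(F\circ p)\le|\nabla F|\circ p$ for any $1$-Lipschitz map $p$. For $f\in L^1(m)$ define
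\[
\Nm(f):=\inf\Big\{\liminf_j\|\nabla F_j\|_2\ \Big|\ F_j\in\Cyl,\ F_j\to f\text{ in }L^1(m)\Big\}.
\]
If $f\in L^2(m)$, the infimum is attained by a sequence converging in $L^2(m)$, as one sees by composing with smooth $1$-Lipschitz truncations and taking a diagonal sequence. In particular,
\begin{equation}\label{easy}
2\Ch^Y(f)\le\Nm(f)^2.
\end{equation}
Call $h\in L^\infty(m)$ \emph{admissible} if $\int Fh\,dm\le\|\nabla F\|_2$ for all $F\in\Cyl$. Such an $h$ has mean zero. As $\Nm$ is sublinear and lower semicontinuous on $L^1(m)$, the Hahn-Banach theorem gives
\begin{equation}\label{dual}
\Nm(f)=\sup\Big\{\int fh\,dm\ \Big|\ h\text{ is admissible}\Big\}.
\end{equation}
The next lemma is proved by the argument of Kuwada's lemma (see \cite[Section 6]{AGS1}).

\begin{lem}\label{linear}
If $h$ is admissible, $|h|\le B$, and $0<\delta<1/B$, then
\[
W_2(m,(1-\delta h)m)^2\le\frac{\delta^2}{1-\delta B}.
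\]
\end{lem}

\begin{proof}
By (T2) it is enough to treat the marginals on $\R^l$. Let $\varphi_0$ be a bounded Lipschitz function on $\R^l$, and put
\[
\varphi_t(y):=\inf_z\Big(\varphi_0(z)+\frac{\|y-z\|_\infty^2}{2t}\Big).
\]
This function is Lipschitz in $(t,y)$ and satisfies $\partial_t\varphi_t+\frac12|\nabla\varphi_t|^2\le0$ almost everywhere. Shifting $t$ and mollifying, we approximate it uniformly by smooth functions which, by convexity, satisfy the inequality everywhere. For each of these,
\begin{align*}
\frac d{dt}\int\varphi_t(1-t\delta h)\,dm&\le-\frac{1-\delta B}2\|\nabla\varphi_t\|_2^2+\delta\|\nabla\varphi_t\|_2\\
&\le\frac{\delta^2}{2(1-\delta B)}.
\end{align*}
Integrate over $[0,1]$, pass to the uniform limit, and apply Kantorovich duality.
\end{proof}

\begin{lem}\label{liminf}
Suppose that all $X_n$ satisfy $\CD(K,\infty)$. If bounded Lipschitz functions $f_n$ converge weakly to $f$ and $\limsup_n\|\lip f_n\|_2\le A<\infty$, then $\Nm(f)\le A$.
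\end{lem}

\begin{proof}
Assume first that the $f_n$ are uniformly bounded. Subtracting constants, we may suppose that $\int f_n\,dm_n=0$ and $|f_n|\le M$. Let $h$ be admissible. Choose $h_n\to h$ strongly and $B>0$ such that $\int h_n\,dm_n=0$ and $|h_n|,|h|\le B$. Fix $\varepsilon,\delta>0$ with $\varepsilon M\le1/4$ and $\delta B\le1/4$.

Apply Lemmas \ref{lift} and \ref{linear} to the densities $1$ and $1-\delta h_n$. We get measures $\pi_n$ with marginals $a_nm_n$ and $b_nm_n$ such that $a_n\le1$, $b_n\le2$, and
\[
\|a_n-1\|_1+\|b_n-1+\delta h_n\|_1\to0,\qquad\limsup_n\int d_n^2\,d\pi_n\le\frac{\delta^2}{1-\delta B}.
\]
Put $\theta:=1-\varepsilon M$ and
\[
\rho_n:=1+\varepsilon f_n,\qquad\sigma_n:=\rho_n-\theta a_n+\theta b_n.
\]
Since $\rho_n\ge\theta\ge\theta a_n$, both are probability densities. We transport $\rho_nm_n$ to $\sigma_nm_n$ by using $\theta\pi_n$ and leaving the rest of the mass in place. This shows that
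\[
\limsup_nW_2(\rho_nm_n,\sigma_nm_n)^2\le\frac{\theta\delta^2}{1-\delta B}.
\]
Write $e_n:=\Ent_{m_n}(\rho_nm_n)-\Ent_{m_n}(\sigma_nm_n)$. Lemma \ref{HWI} and $\rho_n\ge\theta$ give
\begin{equation}\label{upper}
\limsup_ne_n\le\frac{\varepsilon\delta A}{\sqrt{1-\delta B}}+|K|\delta^2.
\end{equation}

For a lower bound, note that $\sigma_n$ and $\rho_n-\theta\delta h_n$ are uniformly bounded and that their difference tends to $0$ in $L^1$. So their entropies differ by $o(1)$. Since $(s\log s)''\le2$ for $s\ge1/2$, Taylor's formula yields
\[
e_n\ge\theta\delta\int h_n\log\rho_n\,dm_n-\delta^2B^2-o(1).
\]
We have $|\log\rho_n-\varepsilon f_n|\le\varepsilon^2M^2$ and $\int f_nh_n\,dm_n\to\int fh\,dm$. Hence
\begin{equation}\label{lower}
\liminf_ne_n\ge\theta\varepsilon\delta\Big(\int fh\,dm-\varepsilon BM^2\Big)-\delta^2B^2.
\end{equation}
Compare \eqref{upper} with \eqref{lower}, divide by $\varepsilon\delta$, and let first $\delta\to0$ and then $\varepsilon\to0$. We obtain $\int fh\,dm\le A$, and \eqref{dual} gives $\Nm(f)\le A$.

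In general, let $f^M$ be a weak limit point of the truncations of $f_n$ at the levels $\pm M$. Then $\Nm(f^M)\le A$ and $\|f-f^M\|_1\le M^{-1}\sup_n\|f_n\|_2^2$. The lower semicontinuity of $\Nm$ finishes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{mosco}}]
Lemma \ref{liminf} and the definition of $\Ch^{X_n}$ give (1) with $\Nm^2/2$ in place of $\Ch^Y$. By Theorem \ref{stabCD}, this applies in particular to the constant sequence $\mathrm{id}:Y\to Y$. Hence $\Nm^2\le2\Ch^Y$, and equality holds by \eqref{easy}. This proves (1).

For (2), we may assume that $\Ch^Y(f)<\infty$. Take $F_j\in\Cyl$ with $F_j\to f$ in $L^2(m)$ and $\|\nabla F_j\|_2^2\to2\Ch^Y(f)$. For fixed $j$,
\[
\limsup_n2\Ch^{X_n}(F_j\circ p_n)\le\|\nabla F_j\|_2^2.
\]
In view of (1), $f_n:=F_{j_n}\circ p_n$ has the required properties if $j_n\to\infty$ sufficiently slowly.
\end{proof}

\subsection{The Riemannian case and heat flow}

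We say that $f_n\to f$ \emph{in energy} if $f_n\to f$ strongly and $\Ch^{X_n}(f_n)\to\Ch^Y(f)<\infty$.

\begin{thm}\label{stabRCD}
Suppose that all $X_n$ satisfy $\RCD(K,\infty)$.
\begin{enumerate}
\item $Y$ satisfies $\RCD(K,\infty)$, and convergence in energy is preserved by linear combinations.
\item If $f_n\to f$ strongly and $t>0$, then $H_tf_n\to H_tf$ in energy. Every point of $\sigma(\Delta_Y)$ is a limit of points of $\sigma(\Delta_{X_n})$.
\item If the $X_n$ are m.m.~spaces, then $Y$ satisfies \eqref{BE} and \eqref{EVI}.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $f_n\to f$ and $g_n\to g$ in energy. Theorem \ref{mosco} and the parallelogram law on $X_n$ give
\[
\Ch^Y(f+g)+\Ch^Y(f-g)\le2\Ch^Y(f)+2\Ch^Y(g).
\]
Applying this to $f+g$ and $f-g$ gives the opposite inequality. Equality forces $f_n\pm g_n\to f\pm g$ in energy.

(2) By \cite[Theorem 2.4]{KS}, Mosco convergence of densely defined closed quadratic forms implies that $\phi(\Delta_{X_n})f_n\to\phi(\Delta_Y)f$ strongly for every continuous $\phi$ vanishing at infinity. The choices $\phi(s)=e^{-ts}$ and $\phi(s)=\sqrt se^{-ts}$ give the first claim. Functions supported near a point of $\sigma(\Delta_Y)$ give the second.

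(3) We claim that $f_n\to f$ in energy implies $|Df_n|\to|Df|$ strongly. We use twice that $\|u-v\|_2^2\le\|u\|_2^2-\|v\|_2^2$ when $0\le v\le u$. Let $F_j$ be as in the proof of Theorem \ref{mosco}. Since $|DF_j|\le|\nabla F_j|$, we have $\E(F_j)\to\E(f)$. So $F_j\to f$ in the Hilbert space $W^{1,2}(Y)$, and therefore $|\nabla F_j|\to|Df|$ in $L^2(m)$. If $j_n\to\infty$ slowly, then $g_n:=F_{j_n}\circ p_n$ converges to $f$ in energy, and $G_n:=|\nabla F_{j_n}|\circ p_n$ converges strongly to $|Df|$. As $|Dg_n|\le G_n$ and their norms have the same limit, $|Dg_n|\to|Df|$ strongly. By (1), $\E(f_n-g_n)\to0$, and the claim follows.

By the claim and (2), both sides of \eqref{BE} for $f_n$ converge strongly. This proves \eqref{BE} on $Y$.

For $\mu,\nu$ with bounded densities, apply (R4) to the compactly supported measures $\mu_n,\nu_n$ of Lemma \ref{lift}. The densities of $H_t\mu_n$ are uniformly bounded and converge strongly. So the first term of \eqref{EVI} is lower semicontinuous by (T1) and (T2), and the other terms converge. For general $\mu,\nu$, use the approximation at the end of the proof of Theorem \ref{stabCD}, the $L^1$-continuity of $H_t$, and the lower semicontinuity of $W_2$ and of the entropy.
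\end{proof}

\begin{proof}[{\bf Proofs of Theorem \ref{main} and Corollary \ref{cpt}}]
A maximal representative exists by Theorem \ref{generic}. Any such representative has the properties in Theorem \ref{main}, by Theorems \ref{universal}, \ref{stabCD}, \ref{mosco}, and \ref{stabRCD}. This also proves (1)$\Rightarrow$(3) in the corollary. Theorem \ref{generic} gives (3)$\Rightarrow$(4)$\Rightarrow$(2), and (2)$\Rightarrow$(1) is trivial. The equivalence of (1) and (2) shows that these pyramids form a closed subset of the compact space $\Pi$.
\end{proof}

\subsection{Continuity of eigenvalues and spectral gaps}

\begin{lem}\label{usc}
Let $X_n$ and $Z$ be extended $\RCD(K,\infty)$ spaces. If $X_n$ converges weakly to $\Py$ and $\Py_Z\subset\Py$, then $\limsup_n\lambda_k(X_n)\le\lambda_k(Z)$. In particular, $\lambda_k(\Py)$ is well defined and $\lambda_k(\Py)\le\lambda_k(Z)$.
\end{lem}

\begin{proof}
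The map from $Z$ to a standard copy is a foliation map and identifies the $L^2$-spaces. It identifies the Cheeger energies as well, by Theorem \ref{mosco} for the constant sequence. So we may assume that $Z$ is standard.

Pass to a subsequence realizing the $\limsup$. Take $1$-Lipschitz maps $q_n:X_n\to Q$ whose laws converge to the measure of $Z$, and apply Proposition \ref{adapted} to their components. The resulting base $Y'$ has a measure-preserving $1$-Lipschitz map to $Z$, given by selecting and truncating coordinates. Thus $\lambda_k(Y')\le\lambda_k(Z)$. Approximating in energy a basis of a $(k+1)$-dimensional subspace of $W^{1,2}(Y')$, we get $\limsup_n\lambda_k(X_n)\le\lambda_k(Y')$ from Theorem \ref{stabRCD} (1). The last assertion is the case of a constant sequence.
\end{proof}

\begin{lem}\label{rellich}
Let $X_n$ be $\RCD(K,\infty)$ m.m.~spaces. Suppose that countably many sequences $(g_n)$ are given, each with $\sup_n(\|g_n\|_\infty+\E(g_n))<\infty$. Then the foliation in Proposition \ref{adapted} can be chosen so that all of them converge strongly.
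\end{lem}

\begin{proof}
By (R2), a positive multiple of $(H_{1/j}g_n)_n$ is an observable for each $j\in\N$. Add these to the given observables. They converge strongly, being coordinates. Since $\|g_n-H_{1/j}g_n\|_2^2\le\E(g_n)/j$, so does $g_n$.
\end{proof}

It remains to deal with eigenfunctions whose $L^2$-mass escapes to sets of vanishing measure. This is where nonnegative curvature enters.

\begin{lem}\label{tail}
For any $0<\Lambda<\Lambda'$ there are $\delta>0$ and $L<\infty$ with the following property. Let $X$ be an $\RCD(0,\infty)$ m.m.~space and let $v\in(0,1)$. Suppose that some $g_0\in W^{1,2}(X)$ satisfies
\[
m(\{g_0\ne0\})\le\delta v,\qquad\E(g_0)<\Lambda\|g_0\|_2^2.
\]
Then there is $f\in W^{1,2}(X)$ such that
\[
0\le f\le L,\qquad m(\{f>0\})\le v\le\|f\|_2^2,\qquad\E(f)\le\Lambda'\|f\|_2^2.
\]
\end{lem}

The proof constructs a subsolution $g$ of the eigenvalue equation and shows that the resolvent of $g^2$ has a Lipschitz logarithm and a heavy tail. We then use a test function of the kind introduced by Brooks \cite{B}.

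\begin{proof}
Choose $\alpha\in(0,1)$ so small that $\kappa:=\sqrt{4\Lambda+2\alpha}$ and $\beta:=\frac12+\alpha$ satisfy $\beta^2\kappa^2(1+\alpha)^2\le\Lambda'$. Since $2\beta>1$, there is $s>1$ with
\begin{equation}\label{s}
(s^\beta-1)^2\frac{\alpha}{10\kappa^2s}\ge\alpha^{-2}.
\end{equation}
Put $\delta:=\alpha/(2\kappa^2s)$, $L:=s^\beta$, and $A:=\{g_0\ne0\}$.

\emph{Step 1: a subsolution.} Let $c$ be the infimum of $\Phi(g):=\E(g)-\Lambda\|g\|_2^2$ over all $g\in W^{1,2}(X)$ with $0\le g\le\mathbf 1_A$. Truncating and rescaling $|g_0|$ shows that $-\Lambda\le c<0$. Take competitors $g_j$, $j\in\N$, with $\Phi(g_j)\le c+2^{-j}$. By locality,
\[
\Phi(g\vee g')+\Phi(g\wedge g')=\Phi(g)+\Phi(g'),
\]
and induction gives $\Phi(g_j\vee\dots\vee g_l)\le c+2^{1-j}$. Bounded monotone sequences converge in $L^2$, where $\Phi$ is lower semicontinuous. So $g:=\limsup_jg_j$ is a minimizer, and $g\ne0$.

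Let $\varphi\in W^{1,2}(X)$ be bounded and nonnegative. For small $t>0$ the function $(1-t\varphi)g$ is a competitor, whence $\E(g,g\varphi)\le\Lambda\int g^2\varphi\,dm$. By the Leibniz rule this reads
\begin{equation}\label{sub}
\E(g^2,\varphi)+2\int|Dg|^2\varphi\,dm\le2\Lambda\int g^2\varphi\,dm.
\end{equation}

\emph{Step 2: a gradient bound.} Let $G:=(\alpha+\Delta_X)^{-1}=\int_0^\infty e^{-\alpha t}H_t\,dt$. This operator is symmetric, preserves positivity, and extends to $L^1$. The bounded function $w:=G(g^2)$ satisfies
\begin{equation}\label{res}
\E(w,\varphi)+\alpha\int w\varphi\,dm=\int g^2\varphi\,dm\qquad(\varphi\in W^{1,2}(X)).
\end{equation}
Insert $\varphi=G\psi$ in \eqref{sub}, where $\psi\ge0$ is bounded. Since $\E(g^2,G\psi)=\int(g^2-\alpha w)\psi\,dm$ and $\psi$ is arbitrary, we obtain
\[
g^2+2G(|Dg|^2)\le(2\Lambda+\alpha)w=\frac{\kappa^2}2w\quad m\text{-a.e.}
\]
On the other hand, \eqref{BE} with $K=0$ and the Cauchy-Schwarz inequality give
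\[
|Dw|\le G(2g|Dg|)\le2w^{1/2}G(|Dg|^2)^{1/2}.
\]
Therefore
\begin{equation}\label{loglip}
|Dw|\le\kappa w,\qquad g^2\le\frac{\kappa^2}2w\mathbf 1_A.
\end{equation}
By (R2), $w$ has a continuous version for which $\log(w+\eta)$ is $\kappa$-Lipschitz for every $\eta>0$. As $w\not\equiv0$, it follows that $w>0$ everywhere. From now on we use only \eqref{res} and \eqref{loglip}. We may thus multiply $w$ and $g^2$ by a common positive constant and assume that
\[
m(\{w>1\})\le v\le m(\{w\ge1\}).
\]

\emph{Step 3: the tail of $w$.} Take $\varphi:=1\wedge(2-w/s)^+$ in \eqref{res}, and write $z:=m(\{w>s\})$. By \eqref{loglip},
\[
-\E(w,\varphi)=\frac1s\int_{\{s<w<2s\}}|Dw|^2\,dm\le4\kappa^2sz
\]
and
\[
\int g^2\varphi\,dm\le\kappa^2s\,m(A)\le\frac{\alpha v}2.
\]
Also $\int w\varphi\,dm\ge m(\{1\le w\le s\})\ge v-z$. Thus $\alpha(v-z)\le4\kappa^2sz+\alpha v/2$. Since $\alpha\le\kappa^2s$, we conclude that
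\begin{equation}\label{heavy}
z\ge\frac{\alpha v}{10\kappa^2s}.
\end{equation}

\emph{Step 4: the test function.} Let $f:=((w\wedge s)^\beta-1)^+$. Then $0\le f\le L$ and $m(\{f>0\})\le v$. By \eqref{s} and \eqref{heavy}, $\|f\|_2^2\ge v/\alpha^2\ge v$. The chain rule and \eqref{loglip} give $|Df|\le\beta\kappa(f+\mathbf 1_{\{w>1\}})$, and so
\[
\E(f)^{1/2}\le\beta\kappa(\|f\|_2+\sqrt v)\le\beta\kappa(1+\alpha)\|f\|_2.
\]
The choice of $\alpha$ now gives $\E(f)\le\Lambda'\|f\|_2^2$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main2}}]
By Theorem \ref{main} and Lemma \ref{usc}, $\limsup_n\lambda_k(X_n)\le\lambda_k(\Py)$. Put $\lambda:=\liminf_n\lambda_k(X_n)$. We may assume that $\lambda<\infty$ and, passing to a subsequence, that it is a limit.

Fix $\Lambda'>\Lambda>\lambda$. It suffices to find a subsequence with an asymptotic metric measure foliation over a space $Y'=(Q,m')$ such that $\lambda_k(Y')\le\Lambda'$. Indeed, such a $Y'$ satisfies $\RCD(0,\infty)$, and $\Py_{Y'}\subset\Py$ by Lemma \ref{meas}. Lemma \ref{usc} then gives $\lambda_k(\Py)\le\Lambda'$.

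By the min-max principle, there are orthonormal functions $f_n^0,\dots,f_n^k$ on $X_n$ such that the spectral measure of $f_n^i$ is supported within $1/n$ of $\lambda_i(X_n)$. After passing to a subsequence, the law of $f_n^i$ converges weakly to some $\nu_i\in\Pb(\R)$, and $\int r^2d\nu_i(r)\le1$.

\emph{Case 1: $\int r^2d\nu_i=1$ for all $i$.} Then the squares of the $f_n^i$ are uniformly integrable. Apply Lemma \ref{rellich} to their truncations at all integer levels. Along the resulting foliation, the $f_n^i$ converge strongly to orthonormal functions $f^i$ on $Y'$. Theorem \ref{mosco} gives $\E(\sum_ic_if^i)\le\lambda\sum_ic_i^2$ for all $c_i\in\R$. Hence $\lambda_k(Y')\le\lambda$.

\emph{Case 2: $\int r^2d\nu_i=1-\theta$ for some $i$ and some $\theta>0$.} Write $f_n^i=u_n+g_n$, where $u_n$ is the truncation of $f_n^i$ at the levels $\pm M_n$. For a constant level $M_n=M$ we have
\[
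\|u_n\|_2^2\to\int(r^2\wedge M^2)\,d\nu_i,\qquad M\|g_n\|_1\to M\int(|r|-M)^+\,d\nu_i.
\]
These limits tend to $1-\theta$ and $0$ as $M\to\infty$. So if $M_n\to\infty$ sufficiently slowly, then $M_n\|g_n\|_1\to0$ and
\[
\|g_n\|_2^2=1-\|u_n\|_2^2-2M_n\|g_n\|_1\to\theta.
\]
By locality,
\[
\E(g_n)=\E(f_n^i,g_n)\le\lambda_k(X_n)\big(\|g_n\|_2^2+M_n\|g_n\|_1\big)+\frac1n.
\]
Thus $\E(g_n)<\Lambda\|g_n\|_2^2$ for large $n$, while $m_n(\{g_n\ne0\})\le M_n^{-2}\to0$.

For each integer $j\ge2$, Lemma \ref{tail} with $v=1/j$ therefore applies for all large $n$. Let $h_n^j$ be the function it provides, and put $h_n^j:=0$ for the other $n$. These functions are bounded by $L$ and have energy at most $\Lambda'L^2$. By Lemma \ref{rellich}, there is a foliation along a subsequence for which $h_n^j\to h^j$ strongly for every $j$. Convergence of the laws and Theorem \ref{mosco} give
\[
m'(\{h^j\ne0\})\le\frac1j\le\|h^j\|_2^2,\qquad\E(h^j)\le\Lambda'\|h^j\|_2^2.
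\]
The unit vectors $h^j/\|h^j\|_2$ tend weakly to $0$ in $L^2(m')$ and have energy at most $\Lambda'$. So the essential spectrum of $\Delta_{Y'}$ meets $[0,\Lambda']$, and $\lambda_k(Y')\le\Lambda'$ in this case too.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{unif}}]
If (1) fails, there are counterexamples $X_n,X_n'$ with $d_{\mathrm{conc}}(X_n,X_n')\to0$. By (P1), they converge weakly to the same pyramid along a subsequence. This contradicts Theorem \ref{main2}.

A measure with a log-concave density defines an $\RCD(0,\infty)$ space with $0<\lambda_k<\infty$. A common dilation preserves the total variation distance, so in (2) we may assume that $\lambda_k(\mu)=1$. The observable distance is at most twice the Prohorov distance \cite{Sh}, hence at most $2\|\mu-\mu'\|_{\mathrm{TV}}$. So (2) follows from (1) after halving $\delta$.
\end{proof}

\begin{ex}\label{negK}
Let $K<0$. Define $V_n\in C^{1,1}(\R)$ by $V_n(x)=x^2/2$ for $x\le n$, followed by $V_n''=K$ on an interval of length $n/|K|$, then $V_n''=0$ on an interval $J_n$ of length $n$, and $V_n''=1$ thereafter. The normalized measures $\mu_n\propto e^{-V_n}dx$ satisfy $\RCD(K,\infty)$ and converge to $\gamma$ in total variation. As $V_n$ is constant on $J_n$, test functions supported in $J_n$ give $\lambda_k(\mu_n)\le(k+1)^2\pi^2/n^2$. This tends to $0$, whereas $\lambda_k(\gamma)=k$.
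\end{ex}

The whole spectrum, unlike the numbers $\lambda_k$, is not determined by the weak limit. For example, the standard Gaussian spaces $\R^n$ and their products with a Gaussian line of variance $2/3$ have the same weak limit, but only the latter have the eigenvalue $3/2$. In positive curvature, the spectral information lost in a quotient can nevertheless be recovered by adapting the representative to the sequence.

\begin{prop}
Let $K>0$, and let $\RCD(K,\infty)$ m.m.~spaces $X_n$ converge weakly to $\Py$. Then there is an $\RCD(K,\infty)$ representative $Y'$ of $\Py$ such that $\sigma(\Delta_{X_n})$ converges to $\sigma(\Delta_{Y'})$ in the Kuratowski sense along a subsequence.
\end{prop}

\begin{proof}
Pass to a subsequence along which the spectra converge to a closed set $\Sigma$. For each $\lambda$ in a countable dense subset of $\Sigma$, choose unit vectors $f_n^\lambda$ whose spectral supports shrink to $\lambda$. The log-Sobolev inequality \cite{LV} gives $t_0=t_0(K)$ such that $\|H_{t_0}f\|_4\le\|f\|_2$ on every $X_n$. Hence each sequence $(f_n^\lambda)_n$ is bounded in $L^4$.

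Apply Lemma \ref{rellich} to the truncations of these functions, taking as the given observables the components of the maps $p_n$ of Theorem \ref{main}. The base $Y'$ dominates $Y$, so it represents $\Py$ by Lemma \ref{meas}. By the $L^4$-bound, $f_n^\lambda$ converges strongly to a unit vector $f^\lambda$. Theorem \ref{stabRCD} (2) gives $H_tf^\lambda=e^{-\lambda t}f^\lambda$, so that $\Sigma\subset\sigma(\Delta_{Y'})$. It also gives the opposite inclusion.
\end{proof}

\appendix
\section{Proof of Lemma \ref{HWI}}

\begin{proof}[{\bf Proof of Lemma \ref{HWI}}]
Put $\mu:=\rho m$ and $u:=\log\rho$, which is a bounded Lipschitz function. Let $(\mu_t)$ be a geodesic from $\mu$ to $\nu$ satisfying \eqref{CD}, and let $\pi_t$ be an optimal plan between $\mu$ and $\mu_t$. Put $S(x,x'):=|u(x)-u(x')|/d(x,x')$, with $S=0$ on the diagonal. Since $\Ent_\mu(\mu_t)\ge0$, we have $\Ent_m(\mu_t)\ge\int u\,d\mu_t$. Hence
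\begin{align*}
t\big(\Ent_m(\mu)-\Ent_m(\nu)\big)+\frac K2t(1-t)W^2&\le\Ent_m(\mu)-\Ent_m(\mu_t)\\
&\le\int(u(x)-u(x'))\,d\pi_t\\
&\le tW\Big(\int S^2\,d\pi_t\Big)^{1/2}.
\end{align*}
The function $S_r(x):=\sup_{d(x,x')<r}S(x,x')$ is universally measurable, and Chebyshev's inequality gives
\[
\int S^2\,d\pi_t\le\int S_r^2\,d\mu+\mathrm{Lip}(u)^2\frac{t^2W^2}{r^2}.
\]
Divide the first estimate by $t$, and let $t\to0$ and then $r\to0$. Since $S_r$ is bounded and decreases to $\lip u=(\lip\rho)/\rho$, the lemma follows.
\end{proof}

\end{document}
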